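\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\G}{\ensuremath{\mathrm{G}_2}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ph}{\varphi}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\GF}{\mathcal G_F}
\newcommand{\kk}{\mathfrak k}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\numberwithin{equation}{section}

\begin{document}

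\title{Curvature and Incompleteness of \G-moduli spaces:\\
Special K\"ahler limits of twisted connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic geometry of the moduli space $\M$ of
torsion-free \G-structures on a twisted connected sum, as the neck is
stretched. After rescaling, $\M$ converges locally to a product of two
\emph{special K\"ahler} manifolds, two Hessian manifolds with cubic
potentials, and a flat factor. Over the special K\"ahler factors the
universal intermediate Jacobian becomes hyperK\"ahler.

We deduce that if one half of the sum comes from a Fano threefold with
very ample anticanonical class, then $\M$ is \emph{incomplete} and its
sectional curvature is \emph{unbounded above and below}. We also give a
simply connected example in which the sectional, Ricci and scalar
curvatures are all unbounded in both directions on one component of $\M$.
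\end{abstract}

\section{Introduction}

The moduli space $\M$ of a compact manifold with holonomy \G\ carries a
natural Riemannian metric, the Hessian of minus the logarithm of the
volume. It is the analogue of the Weil--Petersson metric, and it gives the
kinetic term of M-theory compactified on the manifold. Karigiannis and
Leung~\cite{KL} related the volume to a Yukawa coupling and to a
\emph{universal intermediate Jacobian} $\J\to\M$. They ended by raising
the problem of the curvature of $\M$, and by asking how $\J$ is related to
the hyperK\"ahler intermediate Jacobians of Calabi--Yau geometry.

For quotients of $T^7$ or $T^3\times K3$ the moduli space is locally
symmetric~\cite{L2}. One might therefore hope that the curvature always
has a sign or satisfies a universal bound. Compare Wilson's conjectured
bounds for K\"ahler cones~\cite{W}, the Ooguri--Vafa conjecture of negative
curvature near infinity~\cite{OV}, and the K\"ahler counterexamples
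in~\cite{TW}. General formulae for the derivatives of the potential were
found by Grigorian--Yau~\cite{GY} and Langlais~\cite{L2}, but as far as we
know the question of a sign or a bound had not been decided for full
holonomy. As for completeness, Langlais~\cite{L1} showed that it fails for
generalised Kummer constructions. In this paper we answer both questions
for twisted connected sums of Fano type. The main results, section by
section, are as follows.

Section~\ref{reviewsec} collects the facts that we use. In
Section~\ref{chartsec} we construct flat charts on $\M$ whose size depends
only on the local geometry of the manifold, and not on its diameter,
topology or spectrum. The construction also applies to non-compact
manifolds.

In Section~\ref{blocksec} we apply it to $S^1\times V$, where $V$ is an
asymptotically cylindrical Calabi--Yau threefold. The $L^2$ deformations
form the product of a special K\"ahler manifold $\B$ and a Hessian manifold
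$\K$ with cubic potential.

In Section~\ref{necksec} we prove that, as the neck of any twisted
connected sum is stretched, the rescaled moduli space converges smoothly
on these charts to $\B_+\times\B_-\times\K_+\times\K_-\times\R^m$
(Theorem~\ref{limitthm}). The corresponding limit of $\J$ is hyperK\"ahler
over $\B_+\times\B_-$. This end of $\M$ was described as a smooth manifold
by Nordstr\"om~\cite{N}. The appearance of extended supersymmetry in the
limit was predicted on physical grounds by Guio, Jockers, Klemm and
Yeh~\cite{GJKY}.

Section~\ref{mainsec} contains the applications. Suppose that one of the
two halves is of Fano type (Definition~\ref{fanodefn}). Then the sectional
curvature of $\M$ and the holomorphic sectional curvature of $\J$ are
\emph{unbounded above and below} (Theorem~\ref{curvthm}), and $\M$ is
\emph{incomplete} (Theorem~\ref{incompletethm}). In an example built from
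$\PP^1\times\PP^2$ and $\PP^3$, the Ricci and scalar curvatures are also
unbounded above and below on a single component
(Theorem~\ref{examplethm}). Thus none of these curvatures of $\M$ admits
even a one-sided bound in terms of the topology of the $7$-manifold.

Finally, Section~\ref{conclusionsec} lists some questions that remain open.

\section{Review of \G-moduli and twisted connected sums}\label{reviewsec}

\subsection{The moduli space}

We mostly use the notation of~\cite{KL}, with the orientation convention
of~\cite{J}. For a \G-structure $\ph$ write $\psi=\Theta(\ph)=\ast_\ph\ph$.
The first variation of $3\,\vol_\ph$ in the direction $\xi$ is
$\xi\wedge\psi$, and
\begin{equation}\label{weq}
\Theta(\ph+\xi)=\psi+\ast w(\xi),\qquad w(\xi)=L\xi+N(\xi),\qquad
L=\tfrac43\pi_1+\pi_7-\pi_{27}.
\end{equation}
Here $N$ is a fixed \G-equivariant function that vanishes to second order.

Let $M$ be compact with holonomy \G, and let $\M$ be the space of
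torsion-free \G-structures modulo $\mathrm{Diff}_0(M)$. The period map
$\M\to H^3(M,\R)$ is a local diffeomorphism~\cite[Theorem 10.4.4]{J}, so
$\M$ has flat coordinates. Put $f=3\,\mathrm{Vol}(M)$ and $F=-\log f$. Then
$\mathcal G=\Hess f$ is Lorentzian, while
\[
\GF=\Hess F=f^{-1}\ip{\cdot}{\cdot}
\]
is the normalised $L^2$ metric on harmonic $3$-forms~\cite{KL}. On a level
set of $f$ the two agree up to a constant factor. \emph{The metric on $\M$
is $\GF$ unless we say otherwise.}

Let $g=\Hess Q$ be a Riemannian Hessian metric, and define $A$ by
$g(A_XY,Z)=D^3Q(X,Y,Z)$. For orthonormal $X,Y$ we have~\cite{To}
\begin{equation}\label{seceq}
4\sec(X,Y)=|A_XY|^2-g(A_XX,A_YY).
\end{equation}
The tangent bundle has the K\"ahler metric $Q_{ij}(dx^idx^j+dy^idy^j)$, for
which the zero section is totally geodesic. The universal intermediate
Jacobian $\J$ is locally $T\M$. We give it the K\"ahler metric with $Q=F$.
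The choice $Q=f$ gives the pseudo-K\"ahler metric of~\cite{KL}.

We call $Q$ \emph{special K\"ahler} if $g=\varpi(\cdot,I\cdot)$ for a
constant symplectic form $\varpi$, where $I^2=-1$ at every point. In this
case the tangent bundle, identified with the cotangent bundle by $\varpi$,
is hyperK\"ahler~\cite{Fr,Hi}.

\subsection{$L^2$ Hodge theory}

On a complete manifold let $\HH^k$ be the space of $L^2$ harmonic
$k$-forms, and let $\E^k$ be the $L^2$ closure of $d\Omega^{k-1}_c$. The
space of closed $L^2$ forms is $\HH^k\oplus\E^k$, and we write $\xi_\HH$ for
the harmonic part of $\xi$. The following is immediate by approximation.
If $e\in\E$ and $\gamma$ is closed, then
\begin{equation}\label{stokeseq}
e\wedge\gamma\in\E\ \text{ if }\gamma\in L^\infty,\qquad\qquad
\int e\wedge\gamma=0\ \text{ if }\gamma\in L^2 .
\end{equation}
On a cylinder $\HH^k=0$. On an asymptotically cylindrical manifold the
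elements of $\HH^k$ decay exponentially, and $\HH^k$ is isomorphic to the
image of $H^k_c$ in $H^k$ \cite{APS,Me}. If such a manifold is Ricci-flat,
then $\HH^0=\HH^1=0$.

\subsection{Twisted connected sums}

\begin{defn}
A \emph{building block} is a smooth projective threefold $Z$ with a
morphism $z:Z\to\PP^1$, such that $S=z^{-1}(0)$ is a smooth anticanonical
$K3$ surface and $V=Z\setminus S$ is simply connected.
\end{defn}

Fix a K\"ahler class $\kk$ on $Z$. Fix also a hyperK\"ahler triple
$(\omega^I,\omega^J,\omega^K)$ on $S$ with $[\omega^I]=\kk|_S$ and
$\omega^J+i\omega^K$ holomorphic. Trivialise $z$ smoothly near $S$ and write
$z=e^{-t-i\vartheta}$. By~\cite[Theorem D]{HHN}, $V$ has a Calabi--Yau
structure $(\omega,\Omega)$ with $[\omega]=\kk|_V$, where $\Omega$ has a
simple pole along $S$. It converges exponentially, with all derivatives, to
\[
\bigl(dt\wedge d\vartheta+\omega^I,\
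(d\vartheta-i\,dt)\wedge(\omega^J+i\omega^K)\bigr).
\]
Write $\Omega=\rho+i\hat\rho$. On $S^1\times V$, where $S^1$ has length
$2\pi$, we put
\[
\ph=d\theta\wedge\omega+\rho,\qquad
\psi=\tfrac12\omega^2-d\theta\wedge\hat\rho .
\]

Two such sets of data \emph{match} if there is a diffeomorphism
$S_+\to S_-$ that exchanges $\omega^I$ with $\omega^J$ and reverses
$\omega^K$. Let $M_\pm=S^1\times V_\pm$ and $M_\pm(T)=\{t\le T\}$. Gluing
these two pieces, with $\theta$ and $\vartheta$ exchanged, gives a closed
simply connected manifold $M_T$, the \emph{twisted connected sum}.

\begin{thm}[Kovalev {\cite[Theorem 5.34]{Ko}}; see also \cite{CHNP2,L3}]
\label{gluethm}
For large $T$ there is a torsion-free \G-structure $\ph_T$ on $M_T$, with
holonomy \G, such that $\ph_T-\ph_\pm=O(e^{-\delta T})$ on $M_\pm(T)$ in
every $C^k$ norm, for some $\delta>0$.
\end{thm}

We identify the $M_T$ with one manifold $M$ by stretching the neck. The
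point $\ph_T\in\M$ depends continuously on $T$~\cite{N}, so for large $T$
it lies in a fixed connected component $\M_0$.

\section{Flat charts of uniform size}\label{chartsec}

A complete \G-manifold has \emph{geometry bounded at scale $r$} if its
injectivity radius is at least $r$ and $|\mathrm{Rm}|\le r^{-2}$. We write
$\|\cdot\|$ for the $L^2$ norm, and use the Sobolev space $L^2_8$ with norm
$\|\xi\|_8=\|(1+\Delta)^4\xi\|$. On harmonic forms the two norms are equal.

\begin{prop}\label{chartprop}
For each $r$ there is an $\epsilon>0$ with the following property. Let
$(M,\ph)$ have geometry bounded at scale $r$, and let $B$ be the set of
closed $3$-forms with $\|\zeta\|_8<\epsilon$. There are smooth maps
$R:B\to L^2_8$ and $W:B\cap\HH^3\to\R$, with $W(0)=0$, such that:
\begin{enumerate}
\item[(a)] $\ph+R(\zeta)$ is torsion-free and $R(\zeta)-\zeta\in\E^3$. If
$\ph+\zeta$ is torsion-free, then $R(\zeta)=\zeta$. If $\eta\in\HH^3$, then
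$R(\eta)=\eta+O(\|\eta\|^2)$.
\item[(b)] For $\zeta\in B$ and $\dot\eta\in\HH^3$ we have
$dW_{\zeta_\HH}(\dot\eta)=\ip{\dot\eta}{w(R(\zeta))}$.
\item[(c)] The derivatives of $R$ and $W$ of each order are bounded in
terms of $r$.
\item[(d)] If $M$ is compact, then $\eta\mapsto\ph+R(\eta)$ is a flat chart
of $\M$, in which $f=f(\ph)+\ip{\eta}{\ph}+W(\eta)$.
\end{enumerate}
\end{prop}

\begin{proof}
The metric is Ricci-flat, so all derivatives of its curvature are bounded
in terms of $r$. Hence $\|\cdot\|_8$ is equivalent to the usual Sobolev
norm and controls the $C^4$ norm, and $N$ is a smooth map near $0$ in
$L^2_8$, all with bounds depending only on $r$. The orthogonal projection
$\Pi$ onto $\E^3$ commutes with $\Delta$, so it has norm at most one on
$L^2_8$. By the contraction principle, the equation
\begin{equation}\label{fixedeq}
e=\Pi\bigl(L\zeta+N(\zeta+e)\bigr)
\end{equation}
has a unique small solution $e(\zeta)$. Put $\xi=R(\zeta)=\zeta+e$. This
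map satisfies (c). By elliptic regularity $\xi$ is smooth if $\zeta$ is.

We show that $\tau=d\Theta(\ph+\xi)$ vanishes, by the argument
of~\cite[Theorem 10.3.7]{J}. Equation~\eqref{fixedeq} gives
$\Pi w(\xi)=\Pi(1+L)e$, and $1+L=\frac73\pi_1+2\pi_7$. Therefore
\[
\tau=d\ast(1+L)e=du\wedge\psi+d\alpha\wedge\ph
\]
for a function $u$ and a $1$-form $\alpha$ in $L^2_8$. The two terms are
$L^2$-orthogonal, because $\int du\wedge\psi\wedge d\alpha=0$. Also
$\int d\alpha\wedge d\alpha\wedge\ph=0$, which says that
$\|\pi_{14}d\alpha\|^2=2\|\pi_7d\alpha\|^2$. Hence
\[
\|\pi_{14}\tau\|^2=2\|\pi_7d\alpha\|^2\le\tfrac12\|\pi_7\tau\|^2 .
\]
On the other hand $\ph+\xi$ is closed, so $\tau$ is of type $14$ with
respect to $\ph+\xi$~\cite{Br}. Thus $|\pi_7\tau|\le C|\xi||\tau|$, and for
small $\epsilon$ it follows that $\tau=0$.

If $\ph+\zeta$ is torsion-free, then $\Pi w(\zeta)=0$, so $e=0$
solves~\eqref{fixedeq}. If $\eta$ is harmonic, then so is $L\eta$, and
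$\Pi L\eta=0$. This proves (a).

Now define, for every $\zeta\in B$,
\[
W(\zeta)=\int_M\bigl(3\,\vol_{\ph+\xi}-3\,\vol_\ph-\xi\wedge\psi\bigr).
\]
The integrand is $O(|\xi|^2)$, so the integral converges. Since $w(\xi)$ is
coclosed,
\[
dW_\zeta(\dot\zeta)=\ip{\dot\xi}{w(\xi)}=\ip{\dot\zeta}{w(\xi)},
\]
and this vanishes for $\dot\zeta\in\E^3$. Hence $W(\zeta)=W(\zeta_\HH)$,
which gives (b) and the rest of (c). Part (d) holds because $\ph+R(\eta)$
has period $[\ph]+[\eta]$.
\end{proof}

\begin{rmk}\label{pathrmk}
If $\ph+\zeta$ is torsion-free and $\zeta\in B$, then
$s\mapsto\ph+R(s\zeta)$ joins it to $\ph$ through torsion-free structures.
\end{rmk}

\begin{cor}\label{boundcor}
There is an absolute constant $C$ such that, if $(M,\ph)$ is compact with
holonomy \G\ and geometry bounded at scale $r$, then
$|\sec|\le C\,\mathrm{Vol}(M)/r^7$ at $\ph\in\M$.
\end{cor}

\begin{proof}
Scaling is an isometry of $\M$, so take $r=1$. Then $f(\ph)$ is bounded
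below, and $\|\ph\|^2=\frac73f(\ph)$. The potential $f(\ph)F$ has the $L^2$
metric as its Hessian at $\ph$, and its third derivative there is bounded
by (c) and (d). Now use~\eqref{seceq}.
\end{proof}

We will see in Theorem~\ref{curvthm} that this rate is attained, with both
signs.

\section{Special geometry of a building block}\label{blocksec}

\subsection{The potential}

We apply Proposition~\ref{chartprop} to $S^1\times V$. Its $L^2$ harmonic
$3$-forms are the forms $d\theta\wedge\alpha+\beta$ with $\alpha\in\HH^2(V)$
and $\beta\in\HH^3(V)$. Since there are no $L^2$ harmonic functions or
$1$-forms, they are of type $27$, and $\beta$ is the real part of a
primitive harmonic $(2,1)$-form. In particular the Hessian of $-W$ at the
origin is the $L^2$ metric.

Put $\varpi(\beta,\beta')=\int_V\beta\wedge\beta'$. Any $(2,1)$-form can be
written as $\chi=\iota_\mu\Omega$ with $\mu\in\Omega^{0,1}(T^{1,0}V)$. We
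define a symmetric cubic form by
\begin{equation}\label{Xieq}
\Xi(\chi_1,\chi_2,\chi_3)=\int_V\chi_1\wedge\iota_{\mu_2}\chi_3 .
\end{equation}

\begin{thm}\label{splitthm}
Near the origin, $-W(d\theta\wedge\alpha+\beta)=Q_\K(\alpha)+Q_\B(\beta)$,
where
\[
Q_\K(\alpha)=-2\pi\int_V\bigl(\tfrac12\,\omega\wedge\alpha^2+
\tfrac16\,\alpha^3\bigr)
\]
and $Q_\B$ is special K\"ahler. The third derivative of $Q_\B$ at the
origin in the direction $\operatorname{Re}\chi$, for $\chi\in\HH^{2,1}$, is
$-2\pi\operatorname{Im}\Xi(\chi,\chi,\chi)$.
\end{thm}

\begin{proof}
By uniqueness in~\eqref{fixedeq}, the structure
$\ph'=\ph+R(d\theta\wedge\alpha+\beta)$ is $S^1$-invariant. So
$X=\partial_\theta$ is a bounded Killing field of a Ricci-flat metric, and
$\nabla^*\nabla X=0$. For a cutoff function $\kappa$ this gives
$\int\kappa^2|\nabla X|^2\le4\int|X|^2|d\kappa|^2$. The volume growth is
linear, so the right side can be made arbitrarily small. Hence $X$ is
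parallel. It has length one, because $\ph'-\ph$ tends to zero at infinity.
It follows that
\[
\ph'=(d\theta+a)\wedge\omega'+\rho',\qquad
\Theta(\ph')=\tfrac12\omega'^2-(d\theta+a)\wedge\hat\rho',
\]
where $(\omega',\Omega'=\rho'+i\hat\rho')$ is a Calabi--Yau structure on
$V$ and $a$ is a closed $L^2$ $1$-form. As $\HH^1=0$ we have $a\in\E^1$. So
by~\eqref{stokeseq} the harmonic parts of $\omega'-\omega$ and $\rho'-\rho$
are $\alpha$ and $\beta$. Proposition~\ref{chartprop}(b)
and~\eqref{stokeseq} now give
\begin{align*}
\frac{dW(\dot\alpha,\dot\beta)}{2\pi}
&=\int_V\dot\alpha\wedge\bigl(\tfrac12(\omega'^2-\omega^2)-a\wedge\hat\rho'\bigr)
+\int_V\dot\beta\wedge(\hat\rho'-\hat\rho)\\
&=\int_V\dot\alpha\wedge\bigl(\omega\wedge\alpha+\tfrac12\alpha^2\bigr)
+\varpi(\dot\beta,\Gamma),\qquad \Gamma=(\hat\rho'-\hat\rho)_\HH .
\end{align*}
The first term is independent of $\beta$. This proves the splitting and the
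formula for $Q_\K$. It also shows that $\Gamma$ depends only on $\beta$, and
that $\Hess Q_\B=-2\pi\varpi(\cdot,I\cdot)$ with $I=D\Gamma$.

Set $\alpha=0$ and consider
\[
\Phi(\beta)=\beta+i\Gamma(\beta)=(\Omega'-\Omega)_\HH\in\HH^3(V)\otimes\C .
\]
Any first variation of $\Omega'$ has type $(3,0)+(2,1)$ with respect to
$\Omega'$, so the wedge product of two of them is zero. Thus the image of
$D\Phi$ is isotropic for the complex symplectic form $\varpi$. Its complex
span is isotropic too, and so has real dimension at most $\dim\HH^3(V)$.
Therefore the image of $D\Phi$, which is the graph of $I$, is a complex
subspace. This says that $I^2=-1$. (Compare~\cite{Hi}.)

Finally we differentiate along $\beta=s\operatorname{Re}\chi$ at $s=0$. We
have $\dot\ph'=\operatorname{Re}\chi$ by Proposition~\ref{chartprop}(a).
Then $\dot a=0$, since it is a linear $\mathrm{SU}(3)$-equivariant function
of a primitive $(2,1)$-form. Hence $\dot\Omega'=\chi=\iota_\mu\Omega$. The
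decomposable form $\Omega'$ is a multiple of $\exp(\iota_{\mu_s})\Omega$
with $\mu_s=s\mu+O(s^2)$. So the $(1,2)$ part of $\ddot\Omega'$ is
$\iota_\mu\chi$, and
\[
\varpi(\operatorname{Re}\chi,\ddot\Gamma)
=\operatorname{Im}\varpi(\dot\Phi,\ddot\Phi)
=\operatorname{Im}\int_V\dot\Omega'\wedge\ddot\Omega'
=\operatorname{Im}\Xi(\chi,\chi,\chi).\qedhere
\]
\end{proof}

\begin{defn}
We write $\B(Z)$ and $\K(Z)$ for small neighbourhoods of the origin in
$\HH^3(V)$ and $\HH^2(V)$, with the metrics $\Hess Q_\B$ and $\Hess Q_\K$.
\end{defn}

\subsection{The Yukawa couplings}

Both cubic forms can be computed on $Z$, without knowing the metric.
Contraction with $\Omega$ identifies $T_Z(-S)$ with $\Omega^2_Z$. So the
formula~\eqref{Xieq} also defines a cup product on
$H^{2,1}(Z)\cong H^1(T_Z(-S))$. This is the analogue for the pair $(Z,S)$
of the cubic of Donagi and Markman~\cite{DM}.

\begin{prop}\label{topprop}
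There is an isomorphism $H^{2,1}(Z)\cong\HH^{2,1}(V)$ that preserves $\Xi$
and the pairing $\int\chi\wedge\bar\chi'$. Moreover
\[
\HH^2(V)\cong\ker\bigl(H^2(Z,\R)\to H^2(S,\R)\bigr)/\R[S],
\]
and under this isomorphism
$Q_\K(D)=-2\pi(\frac12\kk\cdot D^2+\frac16D^3)$.
\end{prop}

\begin{proof}
We have $H^k_c(V)=H^k(Z,S)$ and $H^1(S)=H^3(S)=0$. So the image of
$H^k_c(V)$ in $H^k(V)$ is the stated quotient for $k=2$, and is $H^3(Z)$
for $k=3$. By~\eqref{stokeseq} we may compute $Q_\K$ on compactly supported
representatives, which gives the formula for it.

Represent a class in $H^{2,1}(Z)$ by a closed $(2,1)$-form $\chi$. By the
$\partial\bar\partial$-lemma on $S$ we may assume that its pullback to $S$
vanishes. Then $\chi$ decays exponentially on $V$, and we send the class to
$\chi_\HH$. This preserves the pairing by~\eqref{stokeseq}, so it is
injective. Since $H^{3,0}(Z)=0$, it is onto by dimension.

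The form $\chi-\chi_\HH$ is an $L^2$ limit of forms $\bar\partial v$ with
$v$ compactly supported. If $\chi_2,\chi_3\in L^2\cap L^\infty$ are
$\bar\partial$-closed, then $\iota_{\mu_2}\chi_3$ is a
$\bar\partial$-closed $L^2$ form. So we may replace each argument of $\Xi$
in turn by its harmonic part.
\end{proof}

\begin{lemma}\label{linalglemma}
At the origin, $\B(Z)$ has non-negative Ricci curvature. If $\Xi\ne0$, its
scalar curvature there is positive. If none of its sectional curvatures
there is negative, then $\Xi=\ell_1^3+\dots+\ell_k^3$ for some $k\ge0$ and
some mutually orthogonal non-zero linear forms $\ell_i$ on $H^{2,1}(Z)$.
\end{lemma}

\begin{proof}
The form $c=D^3Q_\B$ is the imaginary part of a complex cubic, so
$c(IX,Y,Z)=c(X,IY,Z)$. Thus each $A_X$ anticommutes with $I$ and is
trace-free. Then~\eqref{seceq} gives $4\,\mathrm{Ric}(X,X)=|A_X|^2$, as
in~\cite{Lu}. This proves the first two statements.

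For the last one we use a device of Ejiri~\cite{Ej}. Suppose $c\neq0$, and
let $X$ maximise $c(X,X,X)$ on the unit sphere. Then $A_XX=\lambda X$ with
$\lambda>0$, and the eigenvalues of $A_X$ on $X^\perp$ are at most
$\lambda/2$. On $\{X,IX\}^\perp$ the spectrum of $A_X$ is symmetric about
zero. So if $A_X$ is non-zero there, it has a unit eigenvector $Y$ with
eigenvalue $\nu\in(0,\lambda/2]$, and $4\sec(X,Y)=\nu^2-\lambda\nu<0$.
Otherwise $c$ is the sum of a cubic on $\langle X,IX\rangle$ and a cubic on
the orthogonal complement, and we conclude by induction.
\end{proof}

\subsection{Varying the complex structure}

We will need to know that $\omega$ depends continuously on $\Omega$.

\begin{lemma}\label{cylemma}
Let $\Omega'$ be a holomorphic volume form for a complex structure on $V$,
with $\delta=\|\Omega'-\Omega\|_8$ small. Then there is a unique bounded
$\omega'\in\omega+\E^2$ such that $(\omega',\Omega')$ is a Calabi--Yau
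structure. It satisfies $\|\omega'-\omega\|_8\le C\delta$.
\end{lemma}

\begin{proof}
We must solve $\omega'\wedge\rho'=0$ and
$\omega'^3=\frac32\rho'\wedge\hat\rho'$. Let $\mathcal Z$ be the $L^2$
closure of $\E^2\wedge\rho$, and consider
\[
\mathcal D:\E^2\to\mathcal Z\oplus L^2\Omega^6,\qquad
\mathcal Da=(a\wedge\rho,\,3a\wedge\omega^2).
\]
For $a\in\E^2$, the identity $\int a\wedge a\wedge\omega=0$ bounds the
primitive $(1,1)$ part of $a$ by its other parts. So
$\|a\|\le C\|\mathcal Da\|$, and the range is closed. Taking $a=dd^cu$ shows
that the range contains the second summand, so $\mathcal D$ is an
isomorphism. It commutes with $\Delta$, and so it is also an isomorphism in
$L^2_8$. By the implicit function theorem there is an $\omega'$, obeying
the estimate, that solves the second equation and has
$\omega'\wedge\rho'\perp\mathcal Z$.

Let $J$ be the complex structure of $\Omega$ and put
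$\nu=\ast(\omega'\wedge\rho')$. Then $d^*\nu=0$, and the orthogonality says
that $\bar\partial\nu^{0,1}=0$. Forms in $J\E^1$ satisfy the same two
equations. The component $\nu_1$ of $\nu$ orthogonal to $J\E^1$ also
satisfies $d^*J\nu_1=0$, so it is harmonic and hence zero. Thus
$J\nu\in\E^1$, and $J\nu$ is orthogonal to the coclosed form
$\nu'=\ast(\omega'\wedge\hat\rho')$. But $\omega'\wedge\Omega'$ has type
$(3,2)$ with respect to $\Omega'$, so $\nu'=\pm J\nu+O(\delta|\nu|)$.
Therefore $\nu=0$.

If $\omega_1,\omega_2$ are two solutions, then
$\int(\omega_1-\omega_2)^2\wedge(\omega_1+\omega_2)=0$ by~\eqref{stokeseq}.
Let $\lambda_i$ be their relative eigenvalues, whose product is $1$. The
integrand is a positive multiple of $\sum(2-\lambda_i-\lambda_i^{-1})$, so
every $\lambda_i$ equals $1$.
\end{proof}

\begin{rmk}
Applying Proposition~\ref{chartprop}(b) to $d\theta\wedge\omega'+\rho'$
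shows that the period $(\Omega'-\Omega)_\HH$ of every such $\Omega'$ lies
in the image of $\Phi$. So $\B(Z)$ is the special geometry of the complex
moduli of $V$ with fixed asymptotics. The $L^2$ metric on these moduli was
studied in~\cite{CMR}.
\end{rmk}

\section{Stretching the neck}\label{necksec}

We now fix a twisted connected sum. By Theorem~\ref{gluethm}, the manifolds
$M_\pm$ and $M_T$ have geometry bounded at a scale independent of $T$. Let
$\HH_\pm$ and $\HH_T$ be their spaces of $L^2$ harmonic $3$-forms, and put
$m=b_3(M)-\dim\HH_+-\dim\HH_-$. We regard a form on $M_\pm$ as an $L^2$
form on $M_T$ by restricting it to $M_\pm(T)$ and extending by zero. Finer
results on harmonic forms in this limit are in~\cite{N,L3}, but we need
only the following.

\begin{lemma}\label{harmlemma}
There are linear isometries $j_T:\HH_+\oplus\HH_-\oplus\R^m\to\HH_T$ such
that, as $T\to\infty$,
\begin{enumerate}
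\item[(i)] $\|j_T\eta-\eta\|\to0$ for $\eta\in\HH_\pm$;
\item[(ii)] $\|j_Tx\|_{L^\infty}\to0$ for $x=(x_0,\dots,x_{m-1})\in\R^m$;
\item[(iii)] the first basis vector of $\R^m$ is sent to $\ph_T/\|\ph_T\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\in\HH_\pm$. On the end, $\eta$ and $\ast\eta$ have exponentially
decaying primitives. Cutting these off shows that both forms are $L^2$
limits of compactly supported closed forms. Hence the coexact and exact
parts of $\eta$ on $M_T$ tend to zero in $L^2$. Also $\ph_T/\|\ph_T\|$
tends to zero uniformly, so its inner product with $\eta$ tends to zero.

Apply the Gram--Schmidt process to $\ph_T$, followed by the harmonic parts
of orthonormal bases of $\HH_\pm$, and complete the result to an
orthonormal basis. This gives (i) and (iii).

If (ii) fails, there are unit forms $\nu_T\in j_T(\R^m)$ and points $p_T$
with $|\nu_T(p_T)|\ge c>0$ along a sequence. After passing to a
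subsequence, $(M_T,p_T)$ converges to $M_+$, to $M_-$ or to a cylinder. By
elliptic estimates $\nu_T$ converges to a non-zero $L^2$ harmonic form
$\nu$. There is no such form on a cylinder. On $M_\pm$, part (i) gives
$\|\nu\|^2=\lim\ip{\nu_T}{j_T\nu}=0$, a contradiction.
\end{proof}

We use $j_T$ to transfer the flat chart of Proposition~\ref{chartprop},
centred at $\ph_T$, to a fixed ball in $\HH_+\oplus\HH_-\oplus\R^m$. Put
$f_T=f(\ph_T)$, which grows linearly in $T$.

\begin{thm}\label{limitthm}
On a ball independent of $T$, the metrics $f_T\,\GF$ converge in $C^\infty$
to the product metric of
\[
\B(Z_+)\times\B(Z_-)\times\K(Z_+)\times\K(Z_-)\times\R^m .
\]
Consequently the K\"ahler metric of $\J$, multiplied by $f_T$ and lifted to
$T\M$, converges to the product of the tangent bundles of these factors.
The first two of these are hyperK\"ahler.
\end{thm}

\begin{proof}
Let $W_T$ and $W_\pm$ be the potentials of Proposition~\ref{chartprop}. We
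claim that
\begin{equation}\label{Wlimiteq}
W_T\bigl(j_T(\eta_+,\eta_-,x)\bigr)\longrightarrow
W_+(\eta_+)+W_-(\eta_-)+\tfrac23x_0^2-\tfrac12\sum_{i\ge1}x_i^2
\end{equation}
in $C^\infty$. By Proposition~\ref{chartprop}(c) it is enough to show that
the differentials converge at each small $p=(\eta_+,\eta_-,x)$.

Put $\xi_T=R(j_Tp)$, so that $\|\xi_T\|_8\le C|p|$. Any sequence of values
of $T$ has a subsequence along which $\xi_T$ converges in
$C^3_{\mathrm{loc}}$ on $M_\pm$. The limits $\xi_\pm$ satisfy
$\|\xi_\pm\|_8\le C'|p|<\epsilon$, and $\ph_\pm+\xi_\pm$ is torsion-free.
For $\dot\eta\in\HH_\pm$, Lemma~\ref{harmlemma}(i) gives
\[
\ip{\xi_\pm}{\dot\eta}=\lim\ip{\xi_T}{j_T\dot\eta}=\ip{\eta_\pm}{\dot\eta},
\]
so $\xi_\pm$ has harmonic part $\eta_\pm$. The forms $w(\xi_T)$ are bounded
in $L^2$ and converge locally to $w(\xi_\pm)$. By parts (a) and (b) of
Proposition~\ref{chartprop},
\[
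dW_T(j_T\dot\eta)=\ip{j_T\dot\eta}{w(\xi_T)}\longrightarrow
\ip{\dot\eta}{w(\xi_\pm)}=(dW_\pm)_{\eta_\pm}(\dot\eta).
\]

For $\dot x\in\R^m$ the form $Lj_T\dot x$ is harmonic, so~\eqref{weq} gives
\[
dW_T(j_T\dot x)=\ip{Lj_T\dot x}{j_Tp}
+O\bigl(\|j_T\dot x\|_{L^\infty}\|\xi_T\|^2\bigr).
\]
The error tends to zero by Lemma~\ref{harmlemma}(ii). Since $b_1(M)=0$, the
operator $L$ acts on $\HH_T$ by $\frac43$ on $\ph_T$ and by $-1$ on its
orthogonal complement. This proves~\eqref{Wlimiteq}.

In our chart $f=f_T+h$, where $h=(7f_T/3)^{1/2}x_0+W_T$. So, modulo affine
functions and in every $C^k$ norm,
\[
f_TF=-f_T\log(1+h/f_T)=-W_T+\tfrac76x_0^2+O(f_T^{-1/2}).
\]
This converges to $-W_+-W_-+\frac12|x|^2$, and Theorem~\ref{splitthm}
completes the proof.
\end{proof}

\begin{rmk}
By~\eqref{Wlimiteq}, the Lorentzian metric $-\mathcal G$ converges to the
same product without any rescaling, except that the flat direction $x_0$ is
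timelike. So, up to sign, the pseudo-K\"ahler metric on $\J$ has the same
hyperK\"ahler factors in the limit.
\end{rmk}

The curvature of $\GF$ is $f_T$ times that of $f_T\GF$. Therefore
\emph{any sectional, Ricci or scalar curvature that is non-zero at some
point of the limit gives curvatures of $\M_0$ that diverge linearly in $T$,
with the same sign}. The same holds for $\J$.

\section{Curvature and completeness of the moduli space}\label{mainsec}

\subsection{Blocks of Fano type}

Let $Y$ be a smooth Fano threefold, or more generally a semi-Fano threefold
in the sense of~\cite{CHNP1}. Let $S=\{\sigma=0\}$ be a smooth
anticanonical divisor, and assume that $-K_Y|_S$ is very ample. Let
$\mathcal U\subset H^0(Y,-K_Y)$ be the Zariski open set of sections $u$
that cut out a smooth curve $C_u$ on $S$. These are all the smooth curves
in the linear system, and they have genus $g\ge3$. Put
\[
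Z_u=\{z\,u=\sigma\}\subset Y\times\PP^1 .
\]
This is the blow-up of $Y$ along $C_u$. It is a building block, and it has
$\HH^2(V)=0$ \cite[Proposition 5.7]{CHNP1}.

\begin{defn}\label{fanodefn}
A block of \emph{Fano type} is such a $Z_u$, with a K\"ahler class
restricted from $Y\times\PP^1$.
\end{defn}

Apart from very ampleness, which fails for only a few Fano families, this
is the standard choice of blocks in~\cite{Ko,CHNP2}.

\begin{thm}\label{curvthm}
Let $M$ be a twisted connected sum in which $Z_+$ is of Fano type. Then on
$\M_0$ the sectional curvature is unbounded above and below, and the Ricci
curvature is unbounded above. The holomorphic sectional curvature of $\J$
over $\M_0$ is unbounded above and below. If $Z_-$ is also of Fano type,
then the scalar curvature of $\M_0$ is unbounded above.
\end{thm}

The proof needs two lemmas. The first allows us to change $u$, and the
second provides a good choice of $u$.

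Let $u_s$, for $s\in[0,1]$, be a smooth path in $\mathcal U$ with
$Z_{u_0}=Z_+$. Identify the $Z_{u_s}$ with $Z_+$ by a smooth family of
diffeomorphisms that are the identity on $S$ and commute with $z$ near $S$.
We obtain Calabi--Yau structures $(\omega_s,\Omega_s)$ on $V_+$ with the
same asymptotic limit. Hence we obtain twisted connected sums $\ph_T(s)$ on
the same manifold $M$.

\begin{lemma}\label{connectlemma}
For every $s$ and all large $T$, we have $\ph_T(s)\in\M_0$.
\end{lemma}

\begin{proof}
Near $S$, the form $\Omega_s-\Omega_0$ is the wedge product of $dz/z$ with
a smooth family of $2$-forms whose pullbacks to $S$ vanish. So it decays
exponentially and is continuous in $s$ with values in $L^2_8$. The forms
$\omega_s-\omega_{s'}$ are closed and in $L^2$, so they lie in $\E^2$
because $\HH^2=0$. By Lemma~\ref{cylemma}, $\omega_s-\omega_0$ is also
continuous in $L^2_8$.

Now fix $s$. Theorem~\ref{gluethm} gives
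$\|\ph_T(s')-\ph_T(s)\|_8<\epsilon$ for $s'$ near $s$ and $T$ large. By
Remark~\ref{pathrmk}, the component that contains $\ph_T(s)$ for large $T$
is a locally constant function of $s$.
\end{proof}

\begin{lemma}\label{neglemma}
For some $u\in\mathcal U$, the manifold $\B(Z_u)$ has a negative sectional
curvature at the origin.
\end{lemma}

\begin{proof}
Over $\mathcal U$ we have an orthogonal splitting of variations of Hodge
structure $H^3(Z_u)=H^3(Y)\oplus H^1(C_u)(-1)$, whose first summand is
constant. We use two facts about the second summand.

First, the monodromy of the hyperplane sections of $S$ is Zariski dense in
$\mathrm{Sp}(2g,\R)$ \cite[Th\'eor\`eme 4.4.1]{De}. It follows that \emph{a
flat real endomorphism of $H^1(C_u)$ that commutes with the complex
structure $I_u$ over an open set is a scalar}. Indeed, by analytic
continuation it commutes with $I_u$ over the universal cover of
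$\mathcal U$. The space of such endomorphisms is invariant under monodromy,
and hence under $\mathrm{Sp}(2g,\R)$. So it commutes with all conjugates of
$I_u$, and these span $\mathfrak{sp}(2g,\R)$. In particular $I_u$ is not
flat.

Second, the Jacobians of the curves $C_u$ are the smooth fibres of a
Lagrangian fibration of a compact irreducible hyperK\"ahler manifold of
complex dimension $2g$, namely the Beauville--Mukai system.
Bakker~\cite{Ba} proved that such a fibration is either isotrivial or of
maximal variation. So the period map of the curves has rank $g$ on a dense
open subset of $\mathcal U$. We work on this subset.

Suppose the lemma is false. By Lemma~\ref{linalglemma}, at each $u$ we have
$\Xi=\sum\ell_i^3$ with the $\ell_i$ orthogonal. Our family fixes $S$, so
the Kodaira--Spencer class of $v\in T_u\mathcal U$ comes from a class
$\chi_v\in H^1(T_Z(-S))\cong H^{2,1}(Z_u)$. By Griffiths'
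formula~\cite{V}, the derivative of the Hodge structure along $v$ is, up to
a non-zero constant, the quadratic form
\[
q_v=\Xi(\chi_v,\cdot,\cdot)=\sum\ell_i(\chi_v)\,\ell_i^2 .
\]
Each $q_v$ has $H^{2,1}(Y)$ in its kernel. So every $\ell_i$ that occurs is
a linear form on $H^{1,0}(C_u)$, and at most $g$ of them occur. But the
$q_v$ form a space of dimension $g$. Hence this space is spanned by
$\ell_1^2,\dots,\ell_g^2$, for an orthogonal basis $\ell_1,\dots,\ell_g$ of
$H^{1,0}(C_u)^*$.

This space varies holomorphically with $u$, and its only elements of rank
one are the multiples of the $\ell_i^2$. So, over a small open set, the
dual basis splits $H^{1,0}(C_u)$ into mutually orthogonal holomorphic line
bundles $\mathcal L_i$. Each $\mathcal L_i$ is then parallel for the Chern
connection, which is the $H^{1,0}$ component of the Gauss--Manin
connection. The other component is given by $q_v$, and it maps
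$\mathcal L_i$ to $\overline{\mathcal L}_i$. Therefore
$\mathcal L_1\oplus\overline{\mathcal L}_1$ is flat. The projection onto it
is flat and real, commutes with $I_u$, and is not a scalar. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curvthm}]
Since $\mathcal U$ is connected, Lemma~\ref{connectlemma} lets us assume
that $Z_+=Z_u$ with $u$ as in Lemma~\ref{neglemma}. Then $\Xi\ne0$. By
Lemma~\ref{linalglemma}, at the origin $\B(Z_+)$ has positive scalar
curvature, as well as a negative sectional curvature. Now apply
Theorem~\ref{limitthm}. If $Z_-$ is also of Fano type, then both factors
$\K(Z_\pm)$ are points, and the limit has positive scalar curvature.

The manifold $T\B(Z_+)$ is hyperK\"ahler, so its scalar curvature vanishes.
Hence its holomorphic sectional curvature at the origin has mean zero. It
is not identically zero, because it determines the curvature tensor and
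$\B(Z_+)$ is totally geodesic and not flat. So it takes both signs.
\end{proof}

\subsection{Incompleteness}

\begin{thm}\label{incompletethm}
If $Z_+$ is of Fano type, then $\M_0$ is incomplete.
\end{thm}

\begin{proof}
We first find a diffeomorphism $h$ of $M$ that preserves $\M_0$ and acts on
$H^3(M,\R)$ with
\begin{equation}\label{unipotenteq}
h^*\ne1,\qquad (h^*-1)^2=0 .
\end{equation}
Take a Lefschetz pencil of curves $C_u$. Its vanishing cycles span
$H_1(C_u,\R)$, so some nodal member has a non-zero vanishing cycle. The
corresponding threefold $\{z\,u=\sigma\}$ has one ordinary double point,
which is not on $S$. By Lemma~\ref{connectlemma} we may assume that $Z_+$
is close to this threefold.

By Picard--Lefschetz theory~\cite{V}, the monodromy of a small loop around
the nodal member is the Dehn twist in a $3$-sphere $\Sigma\subset V_+$. Let
$h$ be its product with the identity of $S^1$, extended by the identity to
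$M$. Going round the loop replaces $\ph_T$ by $h^*\ph_T$. So $h$ preserves
$\M_0$, by Lemma~\ref{connectlemma}. On $H_3(M,\R)$ we have
\[
h_*c=c\pm\bigl(c\cdot[S^1\times\Sigma]\bigr)[\Sigma],\qquad
[\Sigma]\cdot[S^1\times\Sigma]=0 .
\]
The twist acts non-trivially on $H^1(C_u)\subset H^3(Z_+)$, and $H_3(V_+)$
maps onto $H_3(Z_+)$. So some $3$-cycle $\Sigma'$ in $V_+$ has
$\Sigma\cdot\Sigma'\ne0$. Pairing with $S^1\times\Sigma'$ and with $\Sigma'$
shows that $[\Sigma]$ and $[S^1\times\Sigma]$ are non-zero in $M$. This
proves~\eqref{unipotenteq}.

Now suppose that $\M_0$ is complete. We claim that any two of its points
are joined by a \emph{segment}, that is, a path whose period moves along a
straight line at constant speed. (This is a case of a theorem of Shima and
Yagi~\cite{SY}.) The set of points joined to a given point $x$ is open,
because the period map is a local diffeomorphism. Let $\gamma_k$ be
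segments from $x$ to points $y_k\to y$, parametrised by $[0,1]$, with
velocities $v_k=[y_k]-[x]$. Their energies are
\[
\int_0^1(F\circ\gamma_k)''=dF_{y_k}(v_k)-dF_x(v_k),
\]
and so are bounded. By completeness and the Arzel\`a--Ascoli theorem, a
subsequence converges to a segment from $x$ to $y$. This proves the claim.

The periods of $\M_0$ fill an open set, so we can choose $\ph\in\M_0$ with
$v=h^*[\ph]-[\ph]\ne0$. By~\eqref{unipotenteq} the points
$(h^{\pm1})^*\ph$ have periods $[\ph]\pm v$. The segments from $\ph$ to
these two points therefore form a single segment. Along it $F$ is strictly
convex. But $F$ takes the same value at all three points, since volume is
invariant under diffeomorphisms. This is a contradiction.
\end{proof}

\subsection{The Ricci and scalar curvatures}

The special K\"ahler factors have non-negative Ricci curvature. To obtain
the other sign we use the factor $\K$.

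\begin{thm}\label{examplethm}
There is a compact simply connected $7$-manifold with holonomy \G, and a
connected component $\M_0$ of its moduli space, on which the sectional,
Ricci and scalar curvatures are all unbounded above and below. The scalar
curvature of $\J$ over $\M_0$ is unbounded above.
\end{thm}

\begin{proof}
Let $Y_+=\PP^1\times\PP^2$, with hyperplane classes $h_1,h_2$, and let
$Y_-=\PP^3$. We apply the orthogonal matching theorem
\cite[Proposition 6.18]{CHNP2} to a primitive embedding of the orthogonal
sum of their Picard lattices in the $K3$ lattice. It gives smooth
anticanonical surfaces $S_\pm\subset Y_\pm$ with matching hyperK\"ahler
triples, whose classes $[\omega^I_\pm]$ come from any prescribed open
subcones of the K\"ahler cones. We require that
\[
[\omega^I_+]=p\,h_1+q\,h_2,\qquad p>2q>0 .
\]
Let $Z_-$ be a block of Fano type for $(Y_-,S_-)$ with $\Xi\ne0$. One
exists by Lemma~\ref{neglemma}.

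\emph{The block $Z_+$.} We use a pencil with a reducible member, as
in~\cite{CHNP1}. Choose general surfaces $P_1,P_2\in|h_2|$ and
$P_3\in|2h_1+h_2|$, so that $P_1+P_2+P_3$ is anticanonical. Blow up
$S_+\cap P_1$, and then the proper transforms of $S_+\cap P_2$ and
$S_+\cap P_3$, in that order. This resolves the pencil spanned by $S_+$ and
$\sum P_i$. The result $Z_+$ is rational, and a general line of the last
exceptional divisor meets $S_+$ once. So $V_+$ is simply connected, and
$Z_+$ is a building block.

The proper transforms $D_i$ of the $P_i$ form a fibre. For
$1\gg b_1\gg b_2\gg b_3>0$, the class $\kk=ph_1+qh_2+\sum b_iD_i$ is
K\"ahler and restricts to $[\omega^I_+]$. By Proposition~\ref{topprop}, the
classes $D_1,D_2$ form a basis of $\HH^2(V_+)$.

The surface $D_i$ is $P_i$ blown up at the points of $S_+\cap P_k\cap P_i$
with $k<i$. These points do not lie on $P_j$ for $j>i$. So
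$D_iD_j^2=P_iP_j^2$ for $i<j$, and $D_1D_2D_3=P_1P_2P_3$. That is,
\[
D_1D_2^2=0,\qquad D_1D_3^2=D_2D_3^2=4,\qquad D_1D_2D_3=2 .
\]
From $D_i\cdot(D_1+D_2+D_3)=0$ we then get
\[
D_1^2D_2=-2,\qquad D_1^2D_3=D_2^2D_3=-6,\qquad D_1^3=8,\qquad D_2^3=6 .
\]

\emph{The factor $\K(Z_+)$.} Write a class near $\kk$, modulo $[S_+]$, as
$ph_1+qh_2+xD_1+yD_2$. Proposition~\ref{topprop} says that the metric of
$\K(Z_+)$ is $2\pi g$, where
\[
g=\begin{pmatrix}2p+2q-8x+2y&-p+2x\\-p+2x&2p+2q-6y\end{pmatrix}.
\]
By~\eqref{seceq}, the Gauss curvature of $g$ is
\begin{equation}\label{gausseq}
\frac{3g_{11}+12g_{12}+g_{22}}{(\det g)^2}=\frac{4(2q-p)}{(\det g)^2}<0 .
\end{equation}
Its derivative at $\kk$ is non-zero, because
\[
\partial_x\det g=-8g_{22}-4g_{12}=-\kk\cdot(4D_1D_2+8D_2D_3)<0 .
\]
So the limit in Theorem~\ref{limitthm} has negative sectional and Ricci
curvatures along $\K(Z_+)$, and positive ones along $\B(Z_-)$.

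\emph{The scalar curvature.} Multiply both hyperK\"ahler triples and both
K\"ahler classes by $\lambda>0$. The data still match, and $\Omega_\pm$ is
multiplied by $\lambda$. By Proposition~\ref{topprop}, the metric of
$\B(Z_\pm)$ at the origin is unchanged, while $\Xi$ is divided by
$\lambda$. The curvature~\eqref{gausseq} is divided by $\lambda^3$. Hence
the scalar curvature of the limit at the origin is
\[
c_1\lambda^{-2}-c_2\lambda^{-3},\qquad c_1,c_2>0 .
\]
Take $\lambda=c_2/c_1$. Then the scalar curvature of the limit vanishes at
the origin and has non-zero derivative along $\K(Z_+)$. So it takes both
signs arbitrarily near the origin, and Theorem~\ref{limitthm} gives all the
statements about $\M_0$.

Finally, the Ricci curvature of $T\K(Z_+)$ is a positive multiple of
$-\partial_i\partial_j\log\det g$. Since $g$ is an affine function of
$(x,y)$, this equals
$\operatorname{Tr}(g^{-1}\partial_ig\,g^{-1}\partial_jg)$, which has
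positive trace. The other factors in the limit of $\J$ are Ricci-flat. So
the scalar curvature of $\J$ over $\ph_T$ tends to $+\infty$.
\end{proof}

\section{Conclusion}\label{conclusionsec}

\subsection{Generalizations}

Lemma~\ref{harmlemma} and the limit~\eqref{Wlimiteq} do not use the product
structure of $M_\pm$. They hold for any gluing of two asymptotically
cylindrical \G-manifolds with $b_1(M)=0$. In every such case, the leading
term of the curvature of $\M$ is determined by the Yukawa couplings of the
$L^2$ harmonic $3$-forms of the two halves.

\subsection{Questions for future study}

Our curvatures diverge as the neck length tends to infinity. The proof of
Theorem~\ref{incompletethm} is by contradiction, and does not identify the
points of the metric completion. We have not answered the following
questions.
\begin{itemize}
\item Does the curvature of $\M_0$ also diverge at finite distance? The
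natural place to look is where $C_u$ acquires a node, with $T$ fixed.
\item Is $\M$ incomplete for every compact manifold with holonomy \G\ and
$b_3>1$?
\item Can $\M$ be locally symmetric when the holonomy is \G\ and $b_3>2$?
Theorem~\ref{curvthm} excludes this for the components considered there.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral
asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc.
77 (1975).
\bibitem{Ba} B. Bakker, \emph{A short proof of a conjecture of Matsushita},
arXiv:2209.00604.
\bibitem{Br} R. L. Bryant, \emph{Some remarks on \G-structures},
Proceedings of the G\"okova Geometry-Topology Conference 2005.
\bibitem{CMR} R. Conlon, R. Mazzeo and F. Rochon, \emph{The moduli space of
asymptotically cylindrical Calabi--Yau manifolds}, Comm. Math. Phys. 338
(2015).
\bibitem{CHNP1} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini,
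\emph{Asymptotically cylindrical Calabi--Yau $3$-folds from weak Fano
$3$-folds}, Geom. Topol. 17 (2013).
\bibitem{CHNP2} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini,
\emph{\G-manifolds and associative submanifolds via semi-Fano $3$-folds},
Duke Math. J. 164 (2015).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math.
IH\'ES 52 (1980).
\bibitem{DM} R. Donagi and E. Markman, \emph{Cubics, integrable systems,
and Calabi--Yau threefolds}, Israel Math. Conf. Proc. 9 (1996).
\bibitem{Ej} N. Ejiri, \emph{Totally real submanifolds in a $6$-sphere},
Proc. Amer. Math. Soc. 83 (1981).
\bibitem{Fr} D. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys.
203 (1999).
\bibitem{GY} S. Grigorian and S.-T. Yau, \emph{Local geometry of the \G\
moduli space}, Comm. Math. Phys. 287 (2009).
\bibitem{GJKY} T. Guio, H. Jockers, A. Klemm and H.-Y. Yeh, \emph{Effective
action from M-theory on twisted connected sum \G-manifolds},
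arXiv:1702.05435.
\bibitem{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om,
\emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential
Geom. 101 (2015).
\bibitem{Hi} N. Hitchin, \emph{The moduli space of complex Lagrangian
submanifolds}, Asian J. Math. 3 (1999).
\bibitem{J} D. Joyce, \emph{Compact Manifolds with Special Holonomy},
Oxford University Press, 2000.
\bibitem{KL} S. Karigiannis and N. C. Leung, \emph{Hodge theory for
\G-manifolds: intermediate Jacobians and Abel--Jacobi maps},
arXiv:0709.2987.
\bibitem{Ko} A. Kovalev, \emph{Twisted connected sums and special
Riemannian holonomy}, J. Reine Angew. Math. 565 (2003).
\bibitem{L3} T. Langlais, \emph{Analysis and spectral theory of
neck-stretching problems}, arXiv:2301.03513.
\bibitem{L1} T. Langlais, \emph{On the incompleteness of \G-moduli spaces
along degenerating families of \G-manifolds}, arXiv:2405.02943.
\bibitem{L2} T. Langlais, \emph{Geometry and periods of \G-moduli spaces},
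arXiv:2410.09987.
\bibitem{Lu} Z. Lu, \emph{A note on special K\"ahler manifolds}, Math. Ann.
313 (1999).
\bibitem{Me} R. Melrose, \emph{The Atiyah--Patodi--Singer Index Theorem},
A K Peters, 1993.
\bibitem{N} J. Nordstr\"om, \emph{Deformations of glued \G-manifolds},
arXiv:0809.4055.
\bibitem{OV} H. Ooguri and C. Vafa, \emph{On the geometry of the string
landscape and the swampland}, Nuclear Phys. B 766 (2007).
\bibitem{SY} H. Shima and K. Yagi, \emph{Geometry of Hessian manifolds},
Differential Geom. Appl. 7 (1997).
\bibitem{To} B. Totaro, \emph{The curvature of a Hessian metric}, Internat.
J. Math. 15 (2004).
\bibitem{TW} T. Trenner and P. M. H. Wilson, \emph{Asymptotic curvature of
moduli spaces for Calabi--Yau threefolds}, J. Geom. Anal. 21 (2011).
\bibitem{V} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry I,
II}, Cambridge University Press, 2002, 2003.
\bibitem{W} P. M. H. Wilson, \emph{Sectional curvatures of K\"ahler
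moduli}, Math. Ann. 330 (2004).
\end{thebibliography}

\end{document}
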